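\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{\bf A multi-stage local lemma for hypergraph colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Lov\'asz showed that an $r$-uniform hypergraph is $c$-colourable if its maximum degree is at most a constant times $c^{r-1}/r$. Wanless and Wood sharpened the constant and obtained exponentially many colourings. We show that for every $c\geq20$ the factor $r$ can be replaced by a polylogarithm of $r$, again with exponentially many colourings. For fixed $c$, all previous bounds lost a power of $r$. For list colourings we replace $r$ by $O(r^{40/\sqrt c}\log^2r)$. Both results rest on a weighted local lemma that controls the bad events that do occur, and that can therefore be applied several times in succession.
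\end{abstract}

\section{Hypergraph Colouring}

The Lov\'asz Local Lemma was invented by Erd\H{o}s and Lov\'asz~\cite{EL} to colour hypergraphs of bounded degree. Throughout, $G$ is an $r$-uniform hypergraph with $n$ vertices, each of which lies in at most $\Delta$ edges. A vertex colouring is \emph{proper} if it leaves no edge monochromatic. We write $P(G,c)$ for the number of proper colourings with colours $1,\dots,c$, and $\chi(G)$ for the least $c$ with $P(G,c)>0$. A \emph{$c$-list-assignment} $L$ gives each vertex $v$ a set $L(v)$ of $c$ colours, and $P(G,L)$ counts the proper colourings that respect these lists.

Erd\H{o}s and Lov\'asz proved that $\chi(G)\leq c$ whenever $\Delta\leq c^{r-1}/(4r)$. Using a counting argument of Rosenfeld~\cite{Ros}, Wanless and Wood~\cite{WW} improved this to the bound $\lceil\frac{r-1}{r-2}((r-2)\Delta)^{1/(r-1)}\rceil$, valid also for lists. Their general theorem \cite[Theorem~3]{WW}, with $\beta=c\,\frac{r-2}{r-1}$, gives the following form of the result.

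\begin{thm}[\cite{WW}]\label{Old}
If $r\geq3$, $c\geq2$ and $\Delta\leq c^{r-1}/(\ee(r-1))$, then $P(G,L)\geq(c/2)^n$ for every $c$-list-assignment $L$.
\end{thm}

Our main result removes the factor $r-1$, up to logarithms.

\begin{thm}\label{Main}
There is an absolute constant $C$ such that if $r\geq3$, $c\geq20$ and
\[\Delta\leq\frac{c^{r-1}}{C\ln^{20}r},\]
then $P(G,c)\geq(c/4)^n$. In particular, $\chi(G)\leq\max\big\{20,\lceil(C\Delta\ln^{20}r)^{1/(r-1)}\rceil\big\}$.
\end{thm}

For lists we prove the following.

\begin{thm}\label{List}
There is an absolute constant $C$ such that if $r\geq3$, $c\geq2$ and
\[\Delta\leq\frac{c^{r-1}}{C\,r^{40/\sqrt c}\ln^2r},\]
then $P(G,L)\geq(c/2)^n$ for every $c$-list-assignment $L$.
\end{thm}

To compare these with earlier work, put $K:=\Delta/c^{r-1}$, fix $c$ and let $r$ grow. Theorem~\ref{Old} needs $K=O(1/r)$. Radhakrishnan and Srinivasan~\cite{RS} reached $K$ of order $(r\ln r)^{-1/2}$ for $c=2$. Building on work of Pluh\'ar~\cite{Plu}, Cherkashin and Kozik~\cite{CK} reached order $r^{-1/c}(\ln r)^{-(c-1)/c}$ for each fixed $c$, which as far as we know is the best previous bound. (These two results only require a bound on the number of edges meeting each edge.) For lists, Shabanov reached $K=r^{-1/2}/8$; see \cite[Section~4.2]{KupS}. Thus Theorem~\ref{Main} gains a power of $r$ for every fixed $c\geq20$, and Theorem~\ref{List} does so among list results for every fixed $c>6400$.

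Bounds with $K=r^{-o(1)}$ were known when any two edges share at most one vertex. For such hypergraphs Kozik and Shabanov~\cite{KS} allow $K$ to be a small constant; their paper describes the earlier results of Szab\'o and of Kostochka and Kumbhat. Theorem~\ref{Main} makes no assumption about intersections. In the other direction, Kostochka and R\"odl~\cite{KR} constructed hypergraphs with $K=O(r\ln c)$ that are not $c$-colourable.

Section~\ref{Framework} presents our local lemma. Section~\ref{Applications} applies it to prove Theorems~\ref{List} and~\ref{Main}, and Section~\ref{Reflection} discusses what remains open.

\section{General Framework}\label{Framework}

Let $(X_v:v\in V)$ be finitely many independent random variables. An \emph{instance} is a finite indexed family $\cA$ of events with the following data. Each $A\in\cA$ has a \emph{weight} $a_A\geq0$ and a nonempty \emph{support} $V(A)\subseteq V$ whose variables determine $A$. Write $|A|:=|V(A)|$. There is also a symmetric \emph{kernel} $\kappa:\cA\times\cA\to[0,1]$ with $\kappa(A,B)=1$ whenever $V(A)\cap V(B)\neq\emptyset$. Unless stated otherwise, $\kappa(A,B)=0$ for disjoint supports. Given an outcome, let
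\[T(A):=\sum_{B\text{ occurs}}\kappa(A,B)\,a_B.\]
Call the outcome \emph{good} if for every $v\in V$,
\begin{equation}\label{Good}
\sum_{A\text{ occurs},\ v\in V(A)}\frac{a_A}{|A|}\,\ee^{T(A)}<1.
\end{equation}

\begin{thm}\label{General}
Suppose that real numbers $x_A\geq0$ satisfy
\begin{equation}\label{Key}
x_A\geq8\,a_A\,\PP(A)\exp\Big(\sum_B\kappa(A,B)\,x_B\Big)\qquad\text{for all }A\in\cA.
\end{equation}
Then the outcome is good with probability at least $\exp(-\sum_Ax_A)$.
\end{thm}

Two consequences of \eqref{Good} are used repeatedly. An event with $a_A\geq|A|$ does not occur. An event of smaller positive weight may occur, but then $T(A)<\ln(|A|/a_A)$.

Define the \emph{load} of $v$ to be $\sum_{A:v\in V(A)}a_A\PP(A)\ee^{|A|/r}$. Taking $x_A=8a_A\PP(A)\ee^{|A|/r}$ gives a criterion in the style of the local lemma used in~\cite{KS}.

\begin{cor}\label{Load}
With the default kernel, if every load is at most $1/(8r)$, then the outcome is good with probability at least $\ee^{-|V|/r}$.
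\end{cor}

Theorem~\ref{General} is derived from a deterministic inequality. For $u\in[0,\infty)^{\cA}$, define
\[T_A(u):=\sum_B\kappa(A,B)u_B,\quad
\Psi_v(u):=\sum_{A:v\in V(A)}\frac{u_A}{|A|}\ee^{T_A(u)},\quad
W(u):=\prod_v\max\{1-\Psi_v(u),0\}.\]
Let $u^A$ be the vector with entries $(1-\kappa(A,B))u_B$, and let $\partial_A$ denote the right derivative in coordinate $A$.

\begin{lem}\label{Derivative}
For all $u$ and $A$, we have $-\partial_AW(u)\leq4\,W(u^A)$.
\end{lem}

\begin{proof}
Since $W$ is nonnegative and nonincreasing, we may assume that $W(u)>0$. Let
\[\delta_v:=\sum_{B:v\in V(B)}\kappa(A,B)\frac{u_B}{|B|}\ee^{T_B(u)},\qquad h_v:=1-\Psi_v(u)+\delta_v,\qquad t_v:=\delta_v/h_v.\]
Then $0<h_v\leq1-\Psi_v(u^A)$ and $1-\Psi_v(u)=h_v(1-t_v)$. Also $\delta_v\leq t_v<1$, so $\sum_vt_v\geq\sum_v\delta_v\geq T_A(u)$. If $v\in V(A)$, then $h_v=1$ and $\partial_A\Psi_v=\delta_v+\ee^{T_A(u)}/|A|$. For all other $v$ we have $\partial_A\Psi_v=\delta_v$. Hence
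\[-\partial_AW(u)=\Big(\prod_vh_v\Big)\bigg(\sum_vt_v\prod_{w\neq v}(1-t_w)+\frac{\ee^{T_A(u)}}{|A|}\sum_{v\in V(A)}\prod_{w\neq v}(1-t_w)\bigg).\]
The first sum is the probability that exactly one of several independent events occurs, so it is at most $1$. Each product in the second sum is at most $\ee^{1-T_A(u)}$. The result follows, since $\prod_vh_v\leq W(u^A)$ and $1+\ee<4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{General}]
For $b\in[0,1]^{\cA}$, let $u$ be the random vector with $u_A=b_Aa_A\one_A$, and let $Z(b):=\EE\,W(u)$. This is a Lipschitz function of $b$ with $Z(0)=1$. The vector $u^A$ is independent of $A$, so Lemma~\ref{Derivative} gives
\[-\partial_AZ(b)\leq4a_A\PP(A)\,Z(b^A).\]
Call $b$ \emph{safe} if $Z(b^A)<2\exp(\sum_B\kappa(A,B)x_B)\,Z(b)$ for every $A$. At a safe point, $Z(b)>0$ and $-\partial_AZ(b)\leq x_AZ(b)$ by \eqref{Key}.

The unsafe points form a closed set. Suppose that it is nonempty, and choose an unsafe $b$ with least coordinate sum. All other points $b'\leq b$ are safe. Integrating one coordinate at a time gives
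\begin{equation}\label{Ratio}
Z(b)\geq\exp\Big(-\sum_Bx_B(b_B-b'_B)\Big)Z(b')\qquad\text{for all }b'\leq b.
\end{equation}
Taking $b'=0$ and then $b'=b^A$ shows that $b$ is safe, a contradiction. So every point is safe, and \eqref{Ratio} holds for $b=(1,\dots,1)$ and $b'=0$. For this $b$, the variable $W(u)$ is at most $1$ and vanishes unless the outcome is good.
\end{proof}

\section{Applications}\label{Applications}

By Theorem~\ref{Old} and the freedom to enlarge $C$, we may assume that $r$ is large. Asymptotic notation refers to $r\to\infty$ and is uniform in everything else. Put
\[\ell:=\ln r,\qquad\theta:=4\ell/r,\qquad K:=\Delta/c^{r-1}.\]

\subsection{List Colouring}

We need the case of \cite[Theorem~3]{WW} in which every constraint forbids a single colouring.

\begin{lem}[\cite{WW}]\label{WWLemma}
Give each of $m$ vertices a list of $c'$ colours. Consider a finite family of pairs $(S,\gamma)$, where $S$ is a nonempty set of vertices and $\gamma$ is a colour. If $\beta\geq1$ and
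$c'\geq\beta+\sum_{(S,\gamma):v\in S}\beta^{1-|S|}$
for every vertex $v$, then in at least $\beta^m$ list colourings no pair $(S,\gamma)$ has all of $S$ coloured $\gamma$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{List}]
By Theorem~\ref{Old}, we may assume that $\sqrt c\geq40$. Let
\[J:=\lfloor\min\{\sqrt c,\ell\}\rfloor,\quad j:=\lceil c/J\rceil,\quad\beta:=c(1-3/J),\quad\rho:=(1-\theta)/c+\theta/\beta.\]
Then $40\leq J\leq j\leq2c/J$ and $c/\beta\leq1+4/J$. Thus $\Delta\rho^{r-1}\leq Kr^{16/J}$. For large $C$, the hypothesis gives $K\leq r^{-20/J}/(\ee J)^2$.

Independently \emph{defer} each vertex with probability $\theta$, and otherwise give it a uniformly random colour from its list. For each edge $e$ and colour $\gamma$, the event that all of $e$ is coloured $\gamma$ gets weight $r$ and support $e$. These events contribute $O(r^{-3})$ to each load.

Next choose a vertex $v$, a set $\Gamma\subseteq L(v)$ of size $J$, and for each $\gamma\in\Gamma$ an edge $e_\gamma\ni v$ and a set $S_\gamma\subseteq e_\gamma-v$. Consider the event that, for each $\gamma\in\Gamma$, the vertices in $S_\gamma$ are deferred and the rest of $e_\gamma-v$ is coloured $\gamma$. Give it support $\bigcup e_\gamma$ and weight $Jr\binom jJ^{-1}\prod_\gamma J\beta^{-|S_\gamma|}$.

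Fix $v$, $\Gamma$ and the edges, and sum the probability times $\prod\beta^{-|S_\gamma|}$ over the sets $S_\gamma$. A vertex other than $v$ that lies in exactly one $e_\gamma$ contributes a factor at most $\rho$. One that lies in $m\geq2$ of them must be deferred, and contributes $\theta\beta^{-m}\leq\theta\ee^4c^{-m}\leq\rho^m$. So the sum is at most $\rho^{J(r-1)}$. A given vertex lies in the support for at most $Jr\Delta^J\binom cJ$ choices of $v$, $\Gamma$ and the edges, and $\binom cJ/\binom jJ\leq(\ee J)^J$. These events therefore contribute at most
$J^2r^2(\ee^2J^2\Delta\rho^{r-1})^J\leq J^2r^{-2}$
to each load. So Corollary~\ref{Load} applies.

Consider a good outcome. No edge is already monochromatic. For $\gamma\in L(v)$, let $D_v^\gamma$ be the sum of $\beta^{-|S|}$ over the edges $e\ni v$ such that every undeferred vertex of $e-v$ is coloured $\gamma$, where $S$ is the set of deferred vertices of $e-v$. If $j$ colours had $D_v^\gamma\geq1/J$, then \eqref{Good} would fail at $v$. So each deferred vertex can keep a list of $c-j$ colours with $D_v^\gamma<1/J$.

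Introduce a pair $(S,\gamma)$ for each edge with deferred part $S$ that could still become monochromatic in $\gamma$ using these lists. Since $c-j\geq\beta+c/J$, Lemma~\ref{WWLemma} shows that an outcome with $m$ deferred vertices has at least $\beta^m$ proper extensions. Finally, for a fixed colouring, the sum of $\PP(\text{outcome})\beta^{-m}$ over the outcomes that it extends is $\rho^n$. Hence $P(G,L)\geq\ee^{-n/r}\rho^{-n}\geq(c/2)^n$.
\end{proof}

\subsection{Proper Colouring}

The rest of this section proves Theorem~\ref{Main}. Theorem~\ref{List} covers $c\geq\ell^2$, so assume that $20\leq c\leq\ell^2$ and $K\leq\ell^{-20}$. Put
\[N:=r/\ell^{18},\qquad t:=\lceil\ell^3\rceil,\qquad b_k:=\frac{k!}{(2.1r)^k},\qquad\mu(O):=|O|\,b_{|O|-1}\]
for nonempty vertex sets $O$. Note that $K/N=o(1/r)$.

There are three stages. We first choose independent sets for $c-2$ \emph{absorbing} colours. The remaining vertices form the \emph{pool}, which we colour with the last two colours. Finally we move at least one vertex of each monochromatic edge to an absorbing colour.

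The danger is that the vertices of some monochromatic edge are all hard to move for a common reason. Such coincidences are visible after the first stage. In the second stage we give the vertices concerned negatively correlated colours, so that an edge containing many of them is very unlikely to be monochromatic.

\subsection{The Absorbing Colours}

Independently give each vertex a \emph{label} and a \emph{depth}. The label equals each $i\in\{1,\dots,c-2\}$ with probability $1/c$, and equals $0$ with probability $2/c$. The depth is uniform in $[0,r]$, and we assume that depths are distinct. A vertex is \emph{shallow} if its depth is at most $4\ell$.

Whenever all vertices of an edge have the same label $i\neq0$, the one of least depth is \emph{displaced}. This rule, and the way we analyse it, come from \cite{RS,Plu,CK}. The set $R_i$ of undisplaced vertices with label $i\neq0$ contains no edge. The pool $U$ consists of the displaced vertices and the vertices with label $0$. A \emph{pool edge} is an edge contained in $U$.

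A \emph{near-edge} is a triple $(f,O,i)$, where $f$ is an edge, $\emptyset\neq O\subseteq f$, all of $O$ has label $0$, and all of $f\setminus O$ has label $i\neq0$. Its \emph{odd set} is $O$ and its \emph{mass} is $\mu(O)$. It is \emph{small} if $|O|\leq\ell^2$. A vertex $y$ is \emph{blocked} if the near-edges with $y\in O$ have total mass at least $1$.

Let $e$ be a pool edge. An \emph{obstruction} for $e$ is a sequence of $t$ small near-edges $(f_j,O_j,i_j)$ with the $f_j$ pairwise disjoint, together with vertices $y_j\in e\cap O_j$. Its \emph{value} is $\prod_j(\ell\mu(O_j)/r)$. Let $\sigma(e)$ be the total value of all obstructions for $e$. Let $\eta(e)$ be $2^{-r}/N$ times the number of pool edges that meet $e$, including $e$ itself. Call $e$ \emph{regular} if $\eta(e)\leq40\ell$, $\sigma(e)\leq1$, and at most $r/300$ vertices of $e$ are displaced.

\begin{lem}\label{StageOne}
With probability at least $\ee^{-n/r}$, the following statements hold.
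\begin{enumerate}
\item[(a)] Every displaced vertex is shallow.
\item[(b)] For each blocked $y$ there is a probability distribution $\pi_y$ on the small near-edges with $y\in O$, in which each has probability at most twice its mass. Moreover, if $\tau(y,z)$ is the probability that independent samples from $\pi_y$ and $\pi_z$ have intersecting edges, then $\sum_z\tau(y,z)\leq20\ell Nr$.
\item[(c)] For every vertex $v$, the sum of $2^{-r}\ee^{\eta(e)/2}$ over the irregular pool edges $e\ni v$ is at most $r^{-16}$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Corollary~\ref{Load} to events of four types. The support of each is the union of the edges named in it.

\emph{Type 1.} A given edge has no shallow vertex and all its vertices have a given label $i\neq0$. The weight is $r$, and the load is $O(r^{-3})$.

\emph{Type 2.} Choose an edge $e$, a set $Y\subseteq e$, a set $I$ of nonzero labels, and pairwise disjoint edges $g_i$ for $i\in I$ with $g_i\cap e=\{y_i\}\subseteq Y$. The event says that:
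\begin{itemize}
\item all of $e\setminus Y$ has label $0$;
\item all of $g_i$ has label $i$, and $y_i$ has least depth in $g_i$;
\item each vertex of $Y$ has some label $i\in I$ and depth at most that of $y_i$.
\end{itemize}
The weight is $2^{-r}(3/2)^{|Y|}/N$. Every pool edge $e$ yields such an event with $Y$ its set of displaced vertices: let $y_i$ be the deepest vertex of $Y$ with label $i$, and let $g_i$ be an edge that displaces it.

Conditioning on the depths $s_i$ of the $y_i$, the sum over $Y$ of weight times probability is at most
\[\frac{c^{-r}}N\prod_{i\in I}\int_0^r\frac34\,c^{-(r-1)}\Big(1-\frac{s_i}r\Big)^{r-1}\ee^{3s_i/4}\,\frac{ds_i}r\leq\frac{c^{-r}}N\Big(\frac4{rc^{r-1}}\Big)^{|I|}.\]
Given $e$, each $(y_i,g_i)$ has at most $r\Delta$ choices. So the events with $v\in e$ contribute $O(K(1+4\ee K)^c/N)$ to the load of $v$, and those with $v$ in some $g_i$ contribute $O(K^2(1+4\ee K)^c/N)$. Both are $o(1/r)$.

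\emph{Type 3.} A given triple $(f,O,i)$ is a near-edge. The weight is $|O|\mu(O)1.01^{|O|}/(Nr)$. Writing $|O|=k+1$, the load is
\[O\Big(\frac KN\sum_{k\geq0}(k+1)(2.02/2.1)^k\Big)=o(1/r).\]

\emph{Type 4.} Choose an edge $e$ and data $(f_j,O_j,i_j,y_j)_{j\leq t}$ as in an obstruction. The event says that all $t$ triples are near-edges, and that every vertex of $e$ is shallow or has label $0$. The weight is $2^{-r}r^{20}$ times the value. The probability is at most
\[(2/c+\theta)^r\prod_j(2/c)^{|O_j\setminus e|}\,c^{-|f_j\setminus(O_j\cup e)|}\,\theta^{|(f_j\cap e)\setminus O_j|}.\]
Among sets of size at most $\ell^2$, adding a vertex multiplies $\mu$ by at most $\ell^2/r$. So, with $h:=|f_j\cap e|-1$, the sum over $O_j$ of $\mu(O_j)$ times the $j$th factor is at most
\[(\theta+\ell^2/r)^h\,c^{-(r-1-h)}\sum_k\binom rk2^k(k+1)b_k=O(c^{-(r-1)}).\]
There are at most $r\Delta c$ choices of $(y_j,f_j,i_j)$, so each $j$ contributes a factor $O(\ell cK)\leq\ee^{-10}$ to the load. Also $2^{-r}(2/c+\theta)^r\leq c^{-r}\ee^{2c\ell}\leq c^{-r}\ee^{2t}$. Whether $v$ is prescribed to lie in $e$ or in a given $f_j$, the triple $(e,y_j,f_j)$ has at most $r\Delta^2$ choices. Hence the load is $O(tr^{20}\ee^{-8t})=o(1/r)$.

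Now consider a good outcome. No event of type 1 occurs, which gives (a).

Call a near-edge \emph{typical} if it is small and its type 3 event has $T\leq10\ell$. Any other near-edge has $1.01^{|O|}\ee^T\geq r^{10}$. By \eqref{Good}, the atypical near-edges containing a given vertex have total mass at most $Nr^2/r^{10}<1/2$. For blocked $y$, let $\pi_y$ be proportional to mass on the typical near-edges with $y\in O$. The near-edges meeting a typical one satisfy $\sum|O|\mu(O)\leq10\ell Nr$. This gives (b).

Let $e$ be a pool edge with displaced set $Y(e)$. Each pool edge meeting $e$ supplies an event of type 2, so every event whose support contains $e$ has $T\geq\eta(e)$. By (a), every obstruction for $e$ yields an event of type 4. Summing over pool edges $e\ni v$, we obtain from \eqref{Good} that
\[\sum_e2^{-r}(3/2)^{|Y(e)|}\ee^{\eta(e)}\leq r^3\qquad\text{and}\qquad\sum_e2^{-r}\sigma(e)\,\ee^{\eta(e)}\leq r^{-18}.\]
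So the three ways of being irregular contribute at most $r^{-17}$ each to the sum in (c).
\end{proof}

\subsection{The Pool}

Fix an outcome satisfying Lemma~\ref{StageOne}. For $y,z\in U$, let $D(y,z)$ be $2^{-r}$ times the number of regular edges containing $y$ and $z$. Put $D(y):=D(y,y)$, so that $D(y)\leq40\ell N$. Let $H:=\ell^4N/r$, and call $y$ a \emph{hub} if $D(y)>H$. A vertex is \emph{free} if it has label $0$ and is neither blocked nor a hub.

We define three symmetric matrices indexed by $U$. Entries not specified are zero.
\begin{itemize}
\item For distinct free $y,z$, let $M(y,z)$ be the minimum of $b_1$ and the sum of $b_{|O|-1}$ over the near-edges with $y,z\in O$.
\item For blocked $y,z$ that are not hubs, let $M'(y,z):=\tau(y,z)/(20\ell Nr)$.
\item For hubs $y,z$, let $M''(y,z):=HD(y,z)/(rD(y)D(z))$.
\end{itemize}
Each $X\in\{M,M',M''\}$ satisfies
\begin{equation}\label{Matrix}
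0\leq X(y,z)\leq1/r,\qquad\sum_zX(y,z)\leq1,\qquad\sum_zX(y,z)D(z)\leq H.
\end{equation}
For $M$ this holds because free vertices are neither blocked nor hubs. For $M'$ use Lemma~\ref{StageOne}(b), and for $M''$ use $\sum_zD(y,z)=rD(y)$. Then \eqref{Matrix} also holds for
\[Q:=(M+M'+M'')/3\qquad\text{and}\qquad\Lambda:=(Q+Q^2)/20.\]
For sets $S,S'$, write $X(S,S')$ for the sum of the entries in $S\times S'$. Let
\[q(S):=Q(S,S)+\|Q\one_S\|_2^2=20\Lambda(S,S).\]
A pool edge $e$ is \emph{clean} if it is regular and $q(e)\leq\ell^2$.

\begin{lem}\label{Clean}
Every clean edge $e$ has at least $0.99r$ free vertices, and $\|M\one_e\|_2\leq3\ell$.
\end{lem}

\begin{proof}
The second claim holds since $M\leq3Q$ entrywise. Suppose that $e$ contains $h$ hubs. At most $2^r\cdot40\ell N$ regular edges $g$ meet $e$, so by Cauchy--Schwarz,
\[3\ell^2\geq M''(e,e)=\frac Hr\sum_g2^{-r}\Big(\sum_{\text{hubs }y\in e\cap g}\frac1{D(y)}\Big)^2\geq\frac Hr\cdot\frac{h^2}{40\ell N}=\frac{\ell^3h^2}{40r^2}.\]
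Thus $h\leq r/300$.

Let $B$ be the set of blocked vertices of $e$ that are not hubs, and suppose that $|B|\geq r/300$. Independently for $j=1,\dots,t$, choose $y_j\in B$ uniformly and then a near-edge from $\pi_{y_j}$. Since $M'(e,e)\leq3\ell^2$, two given samples intersect with probability at most $60\ell^3Nr/|B|^2=O(\ell^{-15})$. So we obtain an obstruction with probability at least $1/2$. Each particular obstruction has probability at most $\prod_j(600\mu(O_j)/r)$. Hence $\sigma(e)\geq\frac12(\ell/600)^t>1$, a contradiction. Since at most $r/300$ vertices of $e$ are displaced, the lemma follows.
\end{proof}

We colour $U$ with $\pm1$ as follows. Each $y\in U$ makes three independent choices:
\begin{itemize}
\item a uniform sign $\varepsilon_y$;
\item a \emph{role}, leader or follower, each with probability $1/2$;
\item a \emph{target} $y^*$, which is $z$ with probability $\Lambda(y,z)$, and is absent with the remaining probability.
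\end{itemize}
A follower whose target is a leader $z$ gets colour $-\varepsilon_z$. Every other vertex $y$ gets colour $\varepsilon_y$. Put $D(y^*):=0$ if the target is absent. Let $\lambda:=1/(\ell^5N)$, and note that $\lambda D(z)\leq1$ and $\lambda H=1/(\ell r)$.

\begin{lem}\label{Opposite}
For every $S\subseteq U$ with $|S|\leq r$, and for either colour,
\[\EE\Big[\one_{\{\text{all of $S$ gets this colour}\}}\exp\Big(\lambda\sum_{y\in S}D(y^*)\Big)\Big]\leq8\cdot2^{-|S|}\,\ee^{-q(S)/160}.\]
\end{lem}

\begin{proof}
By symmetry, take the colour $+1$. Condition on all roles and on the signs of all leaders. Let $\xi_z:=\varepsilon_z$ for leaders and $\xi_z:=0$ for followers. The vertices of $S$ now behave independently, and a follower $y$ gets colour $+1$ with probability $(1-(\Lambda\xi)_y)/2$.

By \eqref{Matrix}, $\EE\,\ee^{\lambda D(y^*)}\leq1+2\lambda H\leq1+1/r$. So a follower contributes a factor at most $\frac12\exp(2/r-(\Lambda\xi)_y)$. A leader in $S$ must have sign $+1$, and then contributes at most $\ee^{2/r}$.

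Let $F$ be the set of followers in $S$. Averaging over the independent symmetric variables $\xi_z$ with $z\notin S$ bounds the required expectation by
\[\ee^2\,2^{-|S|}\exp\big(\tfrac12\|\Lambda\one_S\|_2^2\big)\;\EE_F\exp\big(-\Lambda(F,S\setminus F)\big).\]
The variable $\Lambda(F,S\setminus F)$ has mean at least $q(S)/80-1/40$, because the entries of $\Lambda$ are at most $1/(10r)$. Changing the role of $y$ changes it by at most $(\Lambda\one_S)_y$. The bounded differences inequality~\cite{McD} says that $\EE\exp(\EE f-f)\leq\exp(\sum c_y^2/8)$ when $f$ is a function of independent variables, the $y$th of which affects $f$ by at most $c_y$. So the last expectation is at most $\exp(1/40-q(S)/80+\|\Lambda\one_S\|_2^2/8)$. Finally, $Q$ has operator norm at most $1$, so $\|\Lambda\one_S\|_2^2\leq\|Q\one_S\|_2^2/100\leq q(S)/100$.
\end{proof}

For pool edges $e$ and $g$, let $\kappa_0(e,g):=1$ if they meet, and $\kappa_0(e,g):=\min\{1,M(e,g)\}$ otherwise.

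\begin{lem}\label{StageTwo}
There is a $2$-colouring of $U$ whose set $\cF_1$ of monochromatic edges consists of clean edges and satisfies $\sum_{g\in\cF_1}\kappa_0(e,g)\leq r/\ell^{10}$ for all $e\in\cF_1$.
\end{lem}

\begin{proof}
For each pool edge $e$, each colour, and each choice of targets for the vertices of $e$, let $A$ be the event that these targets are chosen and all of $e$ gets that colour. Its support consists of $e$ and the targets, so $|A|\leq2r$. Its weight is $a_e:=1/(\ell^6N)$ if $e$ is clean, and $a_e:=2r$ otherwise. For events with disjoint supports, let the kernel be $\kappa_0$ of their edges. Define
\[x_A:=8a_e\PP(A)\exp\Big(1+\lambda N\eta(e)+\lambda\sum_{y\in e}D(y^*)\Big).\]
We show that $\sum_B\kappa(A,B)x_B$ is at most the exponent here, which gives \eqref{Key}.

Apply Lemma~\ref{Opposite} to $e$ and to $e-y$. Note that $q(e-y)\geq q(e)-4$, and that $y^*$ does not affect the colours of $e-y$. This yields a number
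\[m(e)=O\big(a_e2^{-r}\exp(\eta(e)/\ell^5-q(e)/160)\big)\]
such that the $x_A$ for $e$ sum to at most $m(e)$, and those with $y^*=z$ sum to at most $\Lambda(y,z)m(e)$.

If $e$ is regular then $m(e)\leq\lambda2^{-r}$. Indeed, either $e$ is clean and $a_e=\lambda/\ell$, or $q(e)>\ell^2$. By Lemma~\ref{StageOne}(c), the irregular edges containing any vertex have $\sum m(e)\leq r^{-14}$. In particular, $\sum_{e\ni z}m(e)\leq\lambda D(z)+r^{-14}$ for all $z$.

Now fix an event $A$ with edge $e$. Apart from a total error $O(r^{-13})$, the contributions to $\sum_B\kappa(A,B)x_B$ are as follows.
\begin{itemize}
\item Events whose edge meets $e$ give at most $\lambda N\eta(e)$.
\item Events whose edge contains a target of $A$ give at most $\lambda\sum_{y\in e}D(y^*)$.
\item Events with a target in $V(A)$ give at most $\lambda\sum_{z\in V(A)}\sum_y\Lambda(y,z)D(y)\leq2r\lambda H$.
\item All other events give at most $\lambda\sum_zM(e,z)D(z)\leq r\lambda H$.
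\end{itemize}
Since $3r\lambda H=3/\ell$, condition \eqref{Key} holds. In a good outcome only clean edges are monochromatic, and each satisfies $\sum_{g\in\cF_1}\kappa_0(e,g)\leq\ell^6N\ln(2r\ell^6N)\leq r/\ell^{10}$.
\end{proof}

\subsection{Recolouring}

Fix a colouring as in Lemma~\ref{StageTwo}. A pair $\{y,z\}$ is \emph{heavy} if $M(y,z)=b_1$. A \emph{conflict} is a heavy pair, or an odd set that consists of free vertices and contains no heavy pair. A singleton odd set has mass $1$, so its vertex is blocked. Hence every conflict has at least two vertices. By the definition of $M$, for distinct $y$ and $z$,
\begin{equation}\label{Conflicts}
\sum_{\text{conflicts }O\supseteq\{y,z\}}b_{|O|-1}\leq M(y,z).
\end{equation}
If a set of free vertices contains no conflict, then it can be added to any $R_i$ without creating an edge. For otherwise, the new vertices of that edge would form an odd set.

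We recolour in two rounds, each with its own nine absorbing colours. The input to a round is a set $\cF\subseteq\cF_1$ with weights $\omega_g\geq1$ such that
\begin{equation}\label{Input}
\sum_{g\in\cF}\kappa_0(e,g)\,\omega_g\leq r/\ell^8\qquad\text{for all }e\in\cF.
\end{equation}
Let $d(z):=\sum_{g\in\cF,\,g\ni z}\omega_g$, which is at most $r/\ell^8$. A free vertex $y$ is \emph{usable} if $d(y)\geq1$ and $\sum_zM(y,z)\sqrt{d(z)}\leq\ell^{-2}$. For each of the nine colours, each usable $y$ tosses an independent coin that shows heads with probability
\[p(y):=\frac{\ln(\ell\,d(y))}{4.3\,r}.\]
For each conflict $O$ of usable vertices and each of the nine colours, there is a \emph{conflict event}, with support $O$, saying that all the corresponding coins show heads.

\begin{lem}\label{Round}
\leavevmode
\begin{enumerate}
\item[(a)] Each $e\in\cF$ has at most $4r/\ell$ free vertices that are not usable.
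\item[(b)] For each $y$, the conflict events $A$ with $y\in V(A)$ satisfy $\sum1.02^{|A|}\PP(A)=O(\ell^{-1/2}/r)$.
\item[(c)] If $S$ is a set of at least $0.49r$ usable vertices, each with $d(y)\geq\delta\geq1$, then the probability that $S$ has no heads is at most $1/(\ell\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{Input},
\[\sum_z\min\{M(e,z),1/r\}\,d(z)\leq\sum_{g\in\cF}\omega_g\min\{M(e,g),1\}\leq r/\ell^8.\]
Consider $\sum_zM(e,z)\sqrt{d(z)}$. The terms with $M(e,z)\leq1/r$ total at most $r/\ell^8$, since $\sqrt{d(z)}\leq d(z)$. The remaining $z$ satisfy $\sum d(z)\leq r^2/\ell^8$. By Cauchy--Schwarz and Lemma~\ref{Clean}, their terms total at most $3r/\ell^3$. So the whole sum is at most $4r/\ell^3$, which gives (a).

Let $O\ni y$ be a conflict of $k+1$ usable vertices. Let $z\in O-y$ maximise $d$, and put $s:=1.02\,rp(z)$. Since $(2.1s)^k\leq k!\,\ee^{2.1s}$ and $2.1\cdot1.02/4.3<1/2$,
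\[\prod_{w\in O-y}1.02\,p(w)\leq(s/r)^k\leq b_k\ee^{2.1s}\leq b_k\sqrt{\ell\,d(z)}.\]
By \eqref{Conflicts}, the sum in (b) is at most $9\cdot1.02\,p(y)\sum_zM(y,z)\sqrt{\ell\,d(z)}$. This proves (b), since $y$ is usable and $p(y)\leq\ell/r$. Part (c) holds because $9\cdot0.49/4.3>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
In the first round take $\cF=\cF_1$ with all weights $1$, and write $d_1$ for $d$. For $e\in\cF_1$, let $\delta_e\geq1$ be a median of $d_1$ over the free vertices of $e$. By Lemmas~\ref{Clean} and~\ref{Round}(a), the set $e^+$ of usable $y\in e$ with $d_1(y)\geq\delta_e$ has size at least $0.49r$. Say that $e$ \emph{survives} if $e^+$ has no heads. This has probability at most $1/(\ell\delta_e)$.

Put $N_1:=r/\ell^{10}$. We apply Theorem~\ref{General} to the survival events and the conflict events. The survival event for $e$ has support $e$, weight $\delta_e/N_1$ and $x$-value $8\ee/(\ell N_1)$. The kernel between survival events is $\kappa_0$, and it is the default kernel otherwise. A conflict event $A$ has weight $|A|$ and
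\[x_A:=8|A|\,1.01^{|A|}\PP(A)=O(1.02^{|A|}\PP(A)).\]
By Lemmas~\ref{StageTwo} and~\ref{Round}(b), the exponent in \eqref{Key} is $o(1)$ for a survival event and $o(|A|)$ for a conflict event $A$. So \eqref{Key} holds. Fix a good outcome. No conflict event occurs, and the set $\cF_2$ of survivors satisfies
\[\sum_{g\in\cF_2}\kappa_0(e,g)\,\delta_g\leq N_1\ln(rN_1)\leq r/\ell^8\qquad\text{for all }e\in\cF_2.\]

We may therefore run the second round with $\cF=\cF_2$ and $\omega_g=\delta_g$. For $e\in\cF_2$, let $e^-$ be the set of $y\in e$ that are usable in this round and have $d_1(y)\leq\delta_e$. Again $|e^-|\geq0.49r$. Now $d(y)\geq\delta_e$ for every $y\in e$, so the event $A_e$ that $e^-$ has no heads has probability at most $1/(\ell\delta_e)$.

We use the lopsided local lemma~\cite{ES,MT} in the following form. Suppose that each bad event says that a given set of independent coins are all heads, or that they are all tails. Join two events if they are of opposite kinds and share a coin. If numbers $x(A)\in[0,1)$ satisfy $\PP(A)\leq x(A)\prod_{B\sim A}(1-x(B))$ for all $A$, then some outcome avoids every bad event.

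Take $x(A_e):=2/(\ell\delta_e)$, and take $x(A):=1.02^{|A|}\PP(A)$ for conflict events. The inequality for $A_e$ follows from Lemma~\ref{Round}(b). A vertex $y$ lies in at most $d_1(y)$ sets $e^-$, each of which has $\delta_e\geq d_1(y)$. So the corresponding values $x(A_e)$ sum to at most $2/\ell$. The inequality for conflict events follows, as $1-2/\ell\geq1/1.02$. Fix an outcome that avoids all these events.

Give colour $i$ to $R_i$. Move every vertex that obtained a head in either round to one absorbing colour for which it did so. Each edge of $\cF_1$ loses a vertex, so the two pool colours now contain no edge. The vertices moved to any one absorbing colour are free and contain no conflict. Hence the colouring is proper.

It remains to count. Choose one such colouring for each outcome satisfying Lemma~\ref{StageOne}. A vertex that ends with absorbing colour $i$ had label $i$ or $0$. A vertex that ends with a pool colour had label $0$ or was shallow. Each of these conditions has probability at most $3/c$. So the outcomes leading to a given colouring have total probability at most $(3/c)^n$. Therefore $P(G,c)\geq\ee^{-n/r}(c/3)^n\geq(c/4)^n$.
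\end{proof}

\section{Reflection}\label{Reflection}

The proof of Theorem~\ref{General} follows the usual pattern of the Local Lemma and of Rosenfeld's method, in that it compares a partition function before and after deleting a neighbourhood. The difference lies in the conclusion. Inequality \eqref{Good} bounds an exponential moment at every vertex, and this is what lets the output of one application serve as the input to the next. We have not made the argument algorithmic.

The statement one would like is that $\Delta\leq\varepsilon c^{r-1}$ implies $c$-choosability for every $c\geq2$, with $\varepsilon>0$ an absolute constant. This would match the degree bound of Kozik and Shabanov~\cite{KS} without their restriction on intersections. We fall short of it in three ways.

First, Theorem~\ref{Main} loses a power of $\ln r$. We have not optimised this power or the constant $C$, and for small $r$ the bound of Wanless and Wood remains better.

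Second, we obtain no improvement for $c\leq19$. Our twenty colours are two for the pool and nine for each round of recolouring. A more careful choice would probably save a few. Two colours seem to need a new idea, because we rely on the pool being uncoloured after the absorbing classes are known.

Third, the division into absorbing colours and pool colours must be the same at every vertex, so the proof of Theorem~\ref{Main} does not extend to lists. Theorem~\ref{List} has a polylogarithmic loss when $c\geq\ln^2r$, but for fixed $c$ it still loses a small power of $r$.

\end{document}
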